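\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{dfnz}[teo]{Definition}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\SS{\mathbb S}\def\EE{\mathbb E}
\def\D{\mathcal D}\def\E{\mathcal E}\def\HH{\mathcal H}
\def\eps{\varepsilon}\def\kk{\underline{k}}

\begin{document}

\title{Motion by curvature of infinite networks:\\ coarsening or crystallization}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We study infinite random networks moving by curvature in the plane, through
their topological changes. We prove that a stationary ergodic flow either coarsens
completely or aligns with a single hexagonal frame; in particular, an isotropic ergodic
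flow always coarsens. We construct stationary flows from every ergodic partition with
finite length density, and we show that finite networks converge exponentially to a
unique limit.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the long time behavior of planar networks that move by curvature, the
curves meeting in threes at angles of $120$ degrees. Mullins~\cite{mullins} proposed this
flow as a model for the grain boundaries of a polycrystal. The effect it is meant to
explain is \emph{coarsening}: small grains disappear, and the length per unit area
decreases to zero.

The theory has been developed mostly for finite networks. Short time existence goes back
to Bronsard and Reitich~\cite{BR}. Mantegazza, Novaga and Pluda~\cite{MNP} described the
first singularity of networks with two triple junctions, and showed that a global flow
has critical limits along sequences of times. General networks are treated
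in~\cite{MNPS}, non--regular initial data in~\cite{INS}, and global weak solutions
in~\cite{brakke,KT}. Pluda and Pozzetta~\cite{PP} proved that a smooth flow converges if
it accumulates at a non--degenerate minimal network.

Coarsening is a statement about infinitely many grains, and it is much less understood.
The difficulty is that a honeycomb, however fine, does not move. A grain with $n$ sides
changes its area at the rate $(n-6)\pi/3$, so one expects the length density to decay like
$t^{-1/2}$ \emph{provided that} a fixed fraction of the grains is not hexagonal. A priori
this fraction could go to zero, leaving a frozen network. We refer to Pluda and
Tonegawa~\cite{PT} for a discussion of the problem and to~\cite{EES} for simulations. We
are not aware of any result that derives coarsening from the symmetries of the system,
with no assumption on the statistics of the grains at later times.

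Let $\SS_t$ be a random network flow whose law is invariant under translations, and let
$\theta$ be the angle of its unit tangent. With $Q$ the unit square, we consider the
\emph{length density} and the \emph{order parameter}
\[
\ell(t)=\EE\int_{\SS_t\cap Q}ds\,,\qquad m(t)=\EE\int_{\SS_t\cap Q}e^{6i\theta}\,ds\,.
\]
The function $\ell$ is nonincreasing, and $|m|\le\ell$, with equality exactly when all
the curves are parallel to the sides of one regular hexagon. The precise notion of flow is
Definition~\ref{flow}. It allows topological changes and higher multiplicities, and it
includes the classical flows with isolated singular points. Our main result is the
following.

\begin{teo}\label{main}
For a stationary ergodic network flow in $\R^2$ with finite initial length density,
exactly one of the following happens as $t\to+\infty$:
\begin{enumerate}
\item \emph{coarsening}: $\ell(t)\to0$;
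\item \emph{crystallization}: $\ell(t)\to\ell_\infty>0$ and there is a deterministic
angle $\vartheta$ such that $m(t)\to\ell_\infty e^{6i\vartheta}$, that is,
$\EE\int_{\SS_t\cap Q}\sin^23(\theta-\vartheta)\,ds\to0$.
\end{enumerate}
In particular, if the law of the flow is invariant under one rotation whose angle is not a
multiple of $60$ degrees, the flow coarsens.
\end{teo}

Thus the flow cannot stall in a patchwork of differently oriented honeycombs, however
large the patches become. The theorem follows from two quantitative estimates. Fix a
smooth radial function $\eta\ge0$ supported in $B_1$ with $\int\eta=1$, put
$\eta_R(x)=R^{-2}\eta(x/R)$ and
\[
M_R(t)=\int_{\SS_t}\eta_R\,e^{6i\theta}\,ds\,,\qquad
\xi(t)=\inf\bigl\{R>0:\ \EE|M_R(t)|\le\ell(t)/2\bigr\}\,.
\]
The length $\xi(t)$ is the scale at which the network loses its orientation.

\begin{prop}\label{quant}
For a stationary network flow with finite initial length density, for almost every $t$ and
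every $R>0$,
\begin{align}
\ell(t)-\EE|M_R(t)|&\le C\,\ell(t)^{5/6}\bigl(R^2|\ell'(t)|\bigr)^{1/6},\label{q1}\\
\ell(t)-\EE|M_R(t)|&\le C\,\ell(t)^{5/6}\bigl(\ell(t)-\ell(t+R^2)\bigr)^{1/6}.\label{q2}
\end{align}
In particular $-\ell'\ge c\,\ell/\xi^2$ as long as $\ell>0$. If $\xi(t)\le A/\ell(t)$ for
almost every $t$, then $\ell(t)\le CA/\sqrt t$.
\end{prop}

The flows to which these results apply exist for general initial data. They come with
grains that move continuously, so the network cannot suddenly vanish.

\begin{teo}\label{exist}
Every partition of the plane (Definition~\ref{grains}) is the initial datum of a network
flow with grains. Every stationary ergodic random partition with finite length density is
the initial datum of a stationary ergodic network flow with grains.
\end{teo}

\begin{cor}\label{voronoi}
Let $u_0$ be an ergodic and isotropic random partition with finite length density, for
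instance the Poisson--Voronoi tessellation. Then one of the following holds:
\begin{enumerate}
\item every stationary flow with grains starting from $u_0$ coarsens;
\item for \emph{every} angle $\vartheta$ there is an ergodic flow with grains starting
from $u_0$ which crystallizes in the direction $\vartheta$.
\end{enumerate}
The first alternative holds if the flow is almost surely unique. In either case, any
measurable choice of a flow that commutes with translations and rotations produces a flow
that coarsens.
\end{cor}

Two things are not proved here. First, we do not exclude the second alternative of the
corollary: uniqueness is not known, and we do not show that the flow of
Theorem~\ref{exist} can be chosen both ergodic and isotropic. Second, the rate $t^{-1/2}$
is obtained only under the assumption on $\xi$. Ergodicity and isotropy alone give no rate
(Section~\ref{examples}).

For finite networks the angle $\theta$ gives a complete answer, which removes the passage
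to subsequences in~\cite[Theorem~1.1]{MNP} and the non--degeneracy assumption
in~\cite{PP}.

\begin{teo}\label{finite}
A global network flow in a flat torus, or in the plane with fixed end--points (see
Section~\ref{finitesec}), converges exponentially fast to a unique critical network as
$t\to+\infty$. The limit may be degenerate and may have higher multiplicity.
\end{teo}

The proof of Theorem~\ref{main} rests on two facts. The order parameter can only change
at the expense of length. On the other hand, a regular network with little curvature has
an almost constant direction modulo $60$ degrees, even if it is disconnected and has an
enormous number of junctions (Proposition~\ref{poincare}). If $\ell_\infty>0$, the second
fact forces order at scale $\sqrt t$ at time $t$. By the first, this order was already
present at a fixed earlier time, on arbitrarily large scales, and ergodicity then gives a
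global direction.

The continuity of $\theta$ modulo $\pi/3$ and its heat equation are used in~\cite{INS},
and $e^{6i\theta}$ is the hexatic order parameter of Halperin and Nelson~\cite{HN}. The
interplay of ergodicity, symmetry and finite dissipation appears in the work of Nanda,
Newman and Stein~\cite{NNS} on the Ising model. The proof of Proposition~\ref{poincare} is
in the spirit of Glimm's interaction potential and of Serre's compensated
integrability~\cite{serre}. Theorem~\ref{exist} uses Ilmanen's elliptic
regularization~\cite{ilmanen}, applied to clusters as in~\cite{SW}, and
Theorem~\ref{finite} uses the lattice--valued cycles familiar from calibrations of Steiner
trees~\cite{MM}.

Section~\ref{defs} contains the definitions and Section~\ref{prelim} the basic properties
of the flow. In Section~\ref{geom} we introduce the quantity that measures how fast the
direction of a network can vary. Section~\ref{long} proves Theorem~\ref{main} and its
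consequences, and Section~\ref{through} proves Theorem~\ref{exist}. We end with some
explicit cases and with finite networks.

\section{Networks and their curvature flow}\label{defs}

\begin{dfnz}
A \emph{regular network} in an open set $U\subset\R^2$ is a relatively closed set
$\SS\subset U$ which, near each of its points $p$, is either an embedded $C^2$ curve
through $p$, or the union of three embedded $C^2$ curves starting at $p$ with angles of
$120$ degrees.
\end{dfnz}

We write $\tau=(\cos\theta,\sin\theta)$ for the unit tangent, $\nu$ for its
counterclockwise rotation, $k=\theta_s$ for the curvature and $\kk=k\nu$. The class of
$\theta$ modulo $\pi/3$ does not depend on the orientation of the curves and is continuous
on $\SS$, also at the junctions.

A varifold $V$ is a Radon measure on $\R^2\times(\R/\pi\Z)$, whose second variable we call
$\theta$; its projection $\mu$ to $\R^2$ is its weight. Convergence of measures is in
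duality with $C_c$. To include degenerate networks we define
\[
\E(V,U)=\inf\Bigl\{\liminf_{j\to\infty}\int_{\SS_j}k^2\,ds:\ \SS_j\text{ regular networks
in }U,\ \SS_j\to V\text{ in }U\Bigr\}.
\]
By a diagonal argument, $\E(\cdot,U)$ is lower semicontinuous.

\begin{dfnz}\label{flow}
Fix $C_0>0$. A \emph{network flow} consists of a Radon measure $\mu_0$ on $\R^2$, a
measurable family of varifolds $V_t$, $t>0$, with weights $\mu_t$ uniformly bounded on
bounded subsets of space--time, and a Radon measure $\D$ on $\R^2\times[0,+\infty)$,
called the dissipation, with the following properties.
\begin{enumerate}
\item[(F1)] For almost every $t$ the varifold $V_t$ is integral and has a generalized
curvature $\kk$. Moreover $|\kk|^2\mu_t\,dt\le\D$ and, for every
$\varphi\in C^1_c(\R^2\times[0,+\infty))$,
\[
\int\varphi(\cdot,0)\,d\mu_0+\iint(\varphi_t+\kk\cdot\nabla\varphi)\,d\mu_t\,dt
=\int\varphi\,d\D\,.
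\]
\item[(F2)] For every ball $B$ and $0<a<b$,
$\ \int_a^b\E(V_t,B)\,dt\le C_0\,\D(\overline B\times[a,b])$.
\item[(F3)] For every $\varphi\in C^1_c(\R^2\times(0,+\infty))$,
\[
\Bigl|\iint\varphi_t\,e^{6i\theta}\,dV_t\,dt\Bigr|\le C_0\int|\varphi|\,d\D
+C_0\Bigl(\int|\nabla\varphi|\,d\D\Bigr)^{1/2}
\Bigl(\iint|\nabla\varphi|\,d\mu_t\,dt\Bigr)^{1/2}.
\]
\end{enumerate}
\end{dfnz}

Condition (F1) is Brakke's inequality, with its defect included in $\D$. Condition (F2) is
the weak form of the $120$ degrees condition, and (F3) is the weak form of the evolution
equation of $\theta$. We do not know whether the flows of~\cite{KT} satisfy all three. The
constants $C,c>0$ depend only on $C_0$ and $\eta$, unless otherwise stated, and
Theorem~\ref{exist} holds with a universal $C_0$. For a weak flow, integrals over $\SS_t$
are understood as integrals with respect to $V_t$, and limits in $t$ are taken outside a
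null set.

\begin{dfnz}\label{grains}
A \emph{partition} is a function $u_0:\R^2\to[0,1]$, the label of the grains, which takes
finitely many values on each bounded set and whose level sets have locally finite
perimeter. A \emph{flow with grains} is a network flow together with a continuous map
$u:[0,+\infty)\to L^1_{\rm loc}(\R^2;[0,1])$ such that $|Du(t)|\le\mu_t$ for almost every
$t$ and
\begin{equation}\label{cont}
\int\zeta\,|u(b)-u(a)|\,dx\le\Bigl(\int_{\R^2\times[a,b]}\zeta\,d\D\Bigr)^{1/2}
\Bigl(\int_a^b\!\!\int\zeta\,d\mu_t\,dt\Bigr)^{1/2}
\end{equation}
for $0\le a<b$ and $0\le\zeta\in C_c(\R^2)$. It \emph{starts from} $u_0$ if $u(0)=u_0$ and
$\mu_0$ is the length measure on the jump set of $u_0$.
\end{dfnz}

A random flow or partition is \emph{stationary} if its law is invariant under the
translations of $\R^2$, and \emph{ergodic} if, in addition, invariant events have
probability $0$ or $1$. It is \emph{isotropic} if its law is invariant under rotations.
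The cells of the Poisson--Voronoi tessellation are given independent uniform labels.

\section{Preliminary results}\label{prelim}

\subsection{Geometric properties of the flow}

\begin{prop}\label{evol}
Let $\SS_t$ be a smooth family of networks with triple junctions $O(t)$, with arbitrary
angles and normal velocity $v$. Let $g$ be smooth and $\pi$--periodic, and let $\varphi$
be Lipschitz with compact support. Then
\begin{align}
\frac d{dt}\int_{\SS_t}\varphi\,g(\theta)\,ds={}&\int_{\SS_t}\bigl[\varphi_tg
+v\,(g\,\partial_\nu\varphi-g'\partial_\tau\varphi)-\varphi\,(g+g'')\,kv\bigr]\,ds\nonumber\\
&-\sum_O\varphi(O)\sum_{j=1}^3\bigl(g(\theta^j)\tau^j+g'(\theta^j)\nu^j\bigr)\cdot O',
\label{gevol}
\end{align}
where the three curves at $O$ are oriented away from it. The last line vanishes if the
networks are regular and $g$ is $\pi/3$--periodic.
\end{prop}

\begin{proof}
Under a normal motion $\theta_t=v_s$ and $(ds)_t=-kv\,ds$. We integrate $\varphi g'v_s$ by
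parts and add the contribution $-\varphi g\,\tau^j\cdot O'$ of the tangential motion of
each end--point. Since $v=\nu^j\cdot O'$ at $O$, this gives~\eqref{gevol}. In the regular
case $g(\theta^j)$ and $g'(\theta^j)$ do not depend on $j$, and
$\sum\tau^j=\sum\nu^j=0$.
\end{proof}

Hence the curvature flow decreases not only the length, but every anisotropic length
$\int g(\theta)\,ds$ with hexagonal symmetry and $g+g''\ge0$.

\begin{cor}\label{classical}
A Brakke flow which is a smooth flow of regular networks outside a locally finite set of
points of space--time is a network flow, with $C_0=35$.
\end{cor}

\begin{proof}
Conditions (F1) and (F2) are immediate. Away from the singular points, (F3) follows
from~\eqref{gevol} with $v=k$ and $g=e^{6i\theta}$, for which $g+g''=-35g$. Near a singular
point, Huisken's monotonicity formula gives $\mu_t(B_r)\le Cr$. Cutting off $\varphi$ in a
parabolic cylinder of radius $r$ therefore produces errors of order
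$r^{-2}r^3+r^{-1}r^{3/2}\|k\|_{L^2}$, which vanish as $r\to0$.
\end{proof}

\subsection{Compactness}

The function $\varphi=(4R^2-|x|^2-2t)_+^3$ satisfies
$\varphi_t-\partial^2_{\tau\tau}\varphi\le0$ for every unit vector $\tau$. Using it in (F1)
we obtain Brakke's local estimate
\begin{equation}\label{mass}
\mu_t(B_R)+\D(B_R\times[0,R^2])\le C\mu_0(B_{2R})\qquad\text{for almost every }t\le R^2.
\end{equation}

\begin{lemma}\label{slices}
Let $V^j_t$ be measurable families of integral varifolds with locally uniformly bounded
mass. Assume that $\mu^j_t\to\mu_t$ for almost every $t$, and that
$\iint|\kk^j|^2d\mu^j_t\,dt$ is bounded on compact sets. Then $\mu_t$ is the weight of an
integral varifold $V_t$ for almost every $t$, and $V^j_t\to V_t$ locally in measure with
respect to $t$.
\end{lemma}

\begin{proof}
On a compact time interval choose $c_n>0$ such that
$\Phi_j(t)=\sum_nc_n\int_{B_n}|\kk^j|^2d\mu_t^j$ has integral at most $1$. By Fatou's
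lemma, $\liminf_j\Phi_j(t)<+\infty$ for almost every $t$. By Allard's compactness
theorem~\cite{allard}, along any sequence of indices for which $\Phi_j(t)$ is bounded,
$V^j_t$ converges to an integral varifold, which is determined by its weight $\mu_t$.
Finally, the set $\{\Phi_j>N\}$ has measure at most $1/N$.
\end{proof}

\begin{lemma}\label{compact}
Consider a sequence of network flows with the same $C_0$, such that $\mu^j_0(B_R)$ is
bounded for every $R$. Along a subsequence, the measures $\mu_0^j$, $V^j_t\,dt$ and $\D^j$
converge to those of a network flow. If the flows have grains, so does the limit, and
$u^j\to u$ in $L^1_{\rm loc}$, locally uniformly in time.
\end{lemma}

\begin{proof}
By~\eqref{mass} we may assume that $\mu^j_0$ and $\D^j$ converge. By (F1) the functions
$t\mapsto\int\zeta\,d\mu^j_t$, for $\zeta\in C^1_c$, have locally bounded variation,
uniformly in $j$. Helly's theorem and Lemma~\ref{slices} then give a subsequence with
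$V^j_t\to V_t$ for almost every $t$. The first variation is linear in the varifold, so
$\kk^j\mu^j_t\,dt\to\kk\,\mu_t\,dt$, and $|\kk|^2\mu_t\,dt\le\D$ by lower semicontinuity.
Thus (F1) and (F3) pass to the limit. Condition (F2) does too, by Fatou's lemma and the
lower semicontinuity of $\E$. The functions $u^j(t)$ are bounded in $BV_{\rm loc}$ and
equicontinuous in time by~\eqref{cont}, which gives the last statement.
\end{proof}

\subsection{Stationary flows}

Consider a stationary flow with $\ell_0=\EE\mu_0(Q)<+\infty$. By~\eqref{mass} the measure
$\EE\D$ is locally finite, hence it is the product of the Lebesgue measure and a measure
$\mathfrak d$ on $[0,+\infty)$. When we take the expectation in (F1), the term
$\kk\cdot\nabla\varphi$ disappears by translation invariance. Therefore
\begin{equation}\label{ell}
\ell(t)=\ell_0-\mathfrak d([0,t])
\end{equation}
for almost every $t$, and we use this formula to define $\ell$ at all times.

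\begin{lemma}\label{stat}
For almost every $t$ and every $\rho>0$,
\begin{equation}\label{elastic}
\EE\,\E(V_t,B_\rho)\le C\rho^2|\ell'(t)|\,.
\end{equation}
For every $R>0$ and almost every $s<t$, setting $\delta=\ell(s)-\ell(t)$,
\begin{equation}\label{incr}
\EE|M_R(t)-M_R(s)|\le C\delta+C\Bigl(\delta\,\ell(s)\,\frac{t-s}{R^2}\Bigr)^{1/2}.
\end{equation}
In particular $|m(t)-m(s)|\le C(\ell(s)-\ell(t))$, so $m(t)$ has a limit $m_\infty$ as
$t\to+\infty$.
\end{lemma}

\begin{proof}
We take the expectation in (F2) and differentiate with respect to $b$. This
gives~\eqref{elastic} for rational $\rho$, and then for all $\rho$ by monotonicity. Next we
use (F3) with $\varphi=\eta_R(x)\psi(t)$, letting $\psi$ tend to the characteristic
function of $[s,t]$. Since $\int\eta_R=1$ and $\int|\nabla\eta_R|=C/R$, the expectation of
the resulting inequality gives~\eqref{incr}, by the Cauchy--Schwarz inequality. The last
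claim follows by letting $R\to+\infty$, as $\EE M_R=m$.
\end{proof}

\section{A geometric quantity}\label{geom}

Along a connected network the oscillation of $\theta$ modulo $\pi/3$ is at most
$\int|k|\,ds$. This bound is useless for us: the networks need not be connected, and in a
ball of radius $\sqrt t$ their total curvature need not be small. We need a Poincar\'e
inequality that depends neither on the topology nor on the fineness of the network. Its
source is embeddedness: two parts of the network with different directions modulo $\pi/3$
cannot cross.

\begin{prop}\label{poincare}
Let $\SS$ be a regular network in $B_{4\rho}$, with length $L$ and $E=\int_\SS k^2\,ds$.
There is a universal constant $C$ such that, for $0<r\le\rho$,
\begin{equation}\label{poinc}
\iint_{\substack{x,y\in\SS\cap B_\rho\\|x-y|<r}}\sin^63\bigl(\theta(x)-\theta(y)\bigr)\,ds(x)\,ds(y)
\le C\,r^3\rho\,\Bigl(E+\frac L{\rho^2}\Bigr)^2.
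\end{equation}
\end{prop}

\begin{proof}
We may assume that $L$ and $E$ are finite. A prime denotes quantities evaluated at $y$,
and we put
\[
\alpha=\theta-\theta',\qquad w=\sin^43\alpha\,,\qquad
W=w\,(\tau\wedge\tau')^2=w\sin^2\alpha\,.
\]
As $|\sin3\alpha|\le3|\sin\alpha|$, we have
\begin{equation}\label{W}
\sin^63\alpha\le9W\,,\qquad|w\sin\alpha|+|\partial_\alpha(w\sin\alpha)|\le C\sqrt W\,.
\end{equation}
Let $\zeta$ be a smooth cutoff equal to $1$ on $B_\rho$, with compact support in
$B_{2\rho}$, $0\le\zeta\le1$ and $|\nabla\zeta|\le2/\rho$. Let $\kappa\ge0$ be smooth,
equal to $1$ on $B_1$ and supported in $B_2$, and put $\kappa_r(z)=r^{-2}\kappa(z/r)$. The
quantity we study is
\[
I(r)=\int_\SS\int_\SS\zeta^2\zeta'^2\,W\,\kappa_r(x-y)\,ds\,ds'.
\]

\emph{Small scales.} For small $r$, two points of $\SS\cap\operatorname{spt}\zeta$ at
distance less than $2r$ are joined in $\SS$ by a path of length $O(r)$. Hence $\alpha$ is
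within $O(r)$ of a multiple of $\pi/3$, so $W=O(r^4)$ and $I(r)=O(r^3)$. The constants
here depend on $\SS$, but we only use that $I(r)\to0$ as $r\to0$.

\emph{The derivative of $I$.} Let $G(z)=z\,\kappa_r(z)$. Then
$\partial_r\kappa_r=-r^{-1}\operatorname{div}G$ and $|G|\le2r\kappa_r$. For any
$2\times2$ matrix $A$ we have
$A\tau\wedge\tau'+\tau\wedge A\tau'=(\operatorname{tr}A)\,\tau\wedge\tau'$. Taking $A=DG$,
and evaluating $G$ at $x-y$, we get
\[
(\tau\wedge\tau')\operatorname{div}G=\partial_s(G\wedge\tau')-\partial_{s'}(\tau\wedge G)\,.
\]
Therefore, with $a=\zeta^2\zeta'^2w\,(\tau\wedge\tau')$,
\[
-r\,\frac{dI}{dr}=\int_\SS\int_\SS a\,\bigl[\partial_s(G\wedge\tau')
-\partial_{s'}(\tau\wedge G)\bigr]\,ds\,ds'.
\]
The integrand does not depend on the orientation of the curves. We integrate the first
term by parts in $s$. At a triple junction, orienting the three curves away from it, the
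boundary terms add up to
\[
-\zeta^2\zeta'^2\,(G\wedge\tau')\sum_{j=1}^3w(\theta^j-\theta')\,\tau^j\wedge\tau'=0\,,
\]
because $w$ is $\pi/3$--periodic and $\sum\tau^j=0$. By~\eqref{W},
\[
|\partial_sa|\le C\zeta\zeta'\sqrt W\,h(x)\,,\qquad h=(|k|+1/\rho)\,\chi_{B_{2\rho}}\,.
\]
The second term is treated in the same way, exchanging $x$ and $y$. The Cauchy--Schwarz
inequality gives
\begin{equation}\label{dI}
\Bigl|\frac{dI}{dr}\Bigr|\le C\iint\zeta\zeta'\sqrt W\,h(x)\,\kappa_r\,ds\,ds'
\le C\sqrt I\,\Bigl(\iint h(x)^2\kappa_r(x-y)\,ds\,ds'\Bigr)^{1/2}.
\end{equation}

\emph{Conclusion.} Let $x\in B_{2\rho}$ and $\sigma\le2\rho$. We compute the first
variation of $\SS$ along the field
$y\mapsto(y-x)\bigl(\max\{|y-x|,\sigma\}^{-1}-(2\rho)^{-1}\bigr)_+$, which has norm at most
$1$. The junctions do not contribute, and we find
\[
\frac{\HH^1(\SS\cap B_\sigma(x))}\sigma\le\frac L{2\rho}+\int_\SS|k|\,ds
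\le\frac L\rho+\sqrt{LE}\le2\rho F\,,\qquad F=E+\frac L{\rho^2}\,.
\]
Hence $\int_\SS\kappa_r(x-y)\,ds'\le C\rho F/r$ for $r\le\rho$. Since
$\int_\SS h^2ds\le2F$, inequality~\eqref{dI} becomes
$|dI/dr|\le C\sqrt I\,F\sqrt{\rho/r}$. Integrating from $0$ we obtain
$I(r)\le Cr\rho F^2$, and~\eqref{poinc} follows from the first inequality in~\eqref{W}.
\end{proof}

The left-hand side of~\eqref{poinc} is lower semicontinuous under convergence of
varifolds. This gives the following.

\begin{cor}\label{poincV}
Inequality~\eqref{poinc} holds for every varifold $V$, with $L=\mu(B_{5\rho})$ and
$E=\E(V,B_{5\rho})$.
\end{cor}

\section{Analysis of the long time behavior}\label{long}

\subsection{Order and dissipation}

\begin{proof}[Proof of Proposition~\ref{quant}]
Fix a time $t$ at which $V_t$ is stationary and~\eqref{elastic} holds, and omit it from the
notation. For $x\in\R^2$ define
\begin{gather*}
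L_R(x)=\int\eta_R(y-x)\,d\mu(y)\,,\qquad M_R(x)=\int\eta_R(y-x)\,e^{6i\theta}\,dV(y,\theta)\,,\\
S(x)=\iint\eta_R(y-x)\,\eta_R(y'-x)\sin^63(\theta-\theta')\,dV(y,\theta)\,dV(y',\theta')\,.
\end{gather*}
By H\"older's inequality,
\[
L_R^2-|M_R|^2=2\iint\eta_R\,\eta_R'\,\sin^23(\theta-\theta')\,dV\,dV'
\le2\,S^{1/3}L_R^{4/3}.
\]
Thus $L_R-|M_R|\le2S^{1/3}L_R^{1/3}$. Since $\EE L_R=\ell$, H\"older's inequality again
gives
\begin{equation}\label{LS}
\ell-\EE|M_R|\le2\,\ell^{1/3}\bigl(\EE\,S^{1/2}\bigr)^{2/3}.
\end{equation}

Let $K\ge2$ and $\rho=KR$. We have $\int\eta_R(y-x)\eta_R(y'-x)\,dx\le CR^{-2}$, and this
integral vanishes unless $|y-y'|<2R$. Corollary~\ref{poincV} with $r=2R$ yields
\[
\frac1{|B_{\rho/2}|}\int_{B_{\rho/2}}S\,dx\le\frac CK
\Bigl(\E(V,B_{5\rho})+\frac{\mu(B_{5\rho})}{\rho^2}\Bigr)^2.
\]
The mean of $S^{1/2}$ on $B_{\rho/2}$ is at most the square root of the left-hand side.
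Taking expectations, by stationarity and~\eqref{elastic},
\[
\EE\,S^{1/2}\le CK^{-1/2}\bigl(K^2R^2|\ell'|+\ell\bigr)\,.
\]
If $0<R^2|\ell'|\le\ell/4$, we choose $K^2=\ell/(R^2|\ell'|)$. Then
$\EE\,S^{1/2}\le C\ell^{3/4}(R^2|\ell'|)^{1/4}$, and~\eqref{LS} gives~\eqref{q1}. If
$\ell'=0$ we let $K\to+\infty$. In the remaining case~\eqref{q1} is trivial.

We now prove~\eqref{q2} at almost every time $s$. It is enough to consider rational $R$,
since both sides are right--continuous in $R$. Let $\delta=\ell(s)-\ell(s+R^2)$. The times
$t\in(s,s+R^2)$ with $R^2|\ell'(t)|\le2\delta$ form a set of positive measure, so we can
choose one at which~\eqref{q1} and~\eqref{incr} hold. Then
\begin{align*}
\ell(s)-\EE|M_R(s)|&\le\delta+\bigl(\ell(t)-\EE|M_R(t)|\bigr)+\EE|M_R(t)-M_R(s)|\\
&\le C\bigl(\delta+\ell(s)^{5/6}\delta^{1/6}+\ell(s)^{1/2}\delta^{1/2}\bigr)\,.
\end{align*}
As $\delta\le\ell(s)$, this is~\eqref{q2}.

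Finally, \eqref{q1} gives $-\ell'\ge c\,\ell/R^2$ whenever $\EE|M_R|\le\ell/2$, hence
$-\ell'\ge c\,\ell/\xi^2$. If $\xi\le A/\ell$, the nondecreasing function $\ell^{-2}$ has
derivative at least $c/A^2$ almost everywhere, as long as $\ell>0$. Thus
$\ell(t)\le CA/\sqrt t$.
\end{proof}

\subsection{Proof of the main result}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\ell_\infty$ be the limit of $\ell$. For almost every $s$, the mean ergodic theorem
shows that $M_R(s)\to m(s)$ in $L^1$ as $R\to+\infty$. Passing to the limit
in~\eqref{q2},
\begin{equation}\label{key}
0\le\ell(s)-|m(s)|\le C\,\ell(s)^{5/6}\bigl(\ell(s)-\ell_\infty\bigr)^{1/6}.
\end{equation}
By Lemma~\ref{stat}, $m(s)\to m_\infty$, and~\eqref{key} gives $|m_\infty|=\ell_\infty$.
If $\ell_\infty>0$, we write $m_\infty=\ell_\infty e^{6i\vartheta}$ and obtain
\[
2\,\EE\int_{Q\times(\R/\pi\Z)}\sin^23(\theta-\vartheta)\,dV_t
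=\ell(t)-\operatorname{Re}\bigl(m(t)e^{-6i\vartheta}\bigr)\to0\,.
\]
If the law is invariant under the rotation of angle $\beta\notin\frac\pi3\Z$, then
$m(t)=e^{6i\beta}m(t)$. Hence $m(t)=0$ for almost every $t$, and $\ell_\infty=0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{voronoi}]
Suppose that a stationary flow starting from $u_0$ has $\ell_\infty>0$. By dominated
convergence, the same is true for a set of its ergodic components of positive measure.
Since $u_0$ is ergodic, almost every component has an initial datum with the law of $u_0$.
By Theorem~\ref{main}, one of them crystallizes in some direction. Rotating it changes
this direction arbitrarily and preserves the law of the initial datum. This is the second
alternative.

If the flow is almost surely unique, the law of $u_0$ determines the law of the flow, and
the second alternative is impossible. A measurable choice commuting with translations and
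rotations is a factor of $u_0$, so it is ergodic and isotropic, and Theorem~\ref{main}
applies.
\end{proof}

\section{The flow through singularities}\label{through}

We prove Theorem~\ref{exist}. The limit of the elliptic regularization is known to be a
Brakke flow~\cite{ilmanen,SW}; the new points are (F2) and (F3). In this section the
constants are universal. In particular, they do not depend on the number of grains.

\subsection{Elliptic regularization}

Let $u_0$ be a partition which is constant outside a disc, with jump set of length $L_0$.
Given $\eps>0$, consider the functions $w(x,z)$ on $\R^2\times\R$ that take the same values
as $u_0$ and equal $u_0(x)$ for $z<0$. Among them we minimize
\[
\int_{J_w\cap\{z\ge0\}}e^{-z/\eps}\,d\HH^2,
\]
where $J_w$ is the jump set. A minimizer $w^\eps$ exists by the direct method. It can be
taken constant outside the cylinder over the disc, because the cylinder is convex.
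Comparison with $w=u_0$ shows that the minimum is at most $\eps L_0$.

Let $\Sigma$ be the support of $\HH^2$ restricted to $J_{w^\eps}\cap\{z>0\}$, with unit
normal $n=(n_h,n_3)$. Its generalized mean curvature is $H=-n_3\,n/\eps$, with horizontal
part $H_h$. Replacing $w^\eps$ by a constant in a ball, we see that
\begin{equation}\label{area}
\HH^2(\Sigma\cap B_r(P))\le Cr^2\qquad\text{if }r\le10\eps\text{ and }B_r(P)\subset\{z>0\}\,.
\end{equation}
We regard $t=\eps z$ as time, but balls $B_r(P)$ always refer to the variables $(x,z)$. Let
$\Sigma_t$ be the horizontal slice at time $t$. Define $A^\eps$ as the image in the
variables $(x,t)$ of the measure $\eps\HH^2$ on $\Sigma$, and
\[
\D^\eps=|H|^2A^\eps,\qquad\mu^\eps_t=|n_h|\,\HH^1|_{\Sigma_t}\,.
\]
By the coarea formula, $A^\eps=\mu^\eps_t\,dt+\eps^2\D^\eps$. The first variation along the
field $\varphi(x,\eps z)e_3$ gives
\begin{equation}\label{F1eps}
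\iint\varphi_t\,d\mu^\eps_t\,dt+\int H_h\cdot\nabla\varphi\,dA^\eps=\int\varphi\,d\D^\eps
\qquad\text{for }\varphi\in C^1_c(\R^2\times(0,+\infty))\,.
\end{equation}
Hence the derivative of $p(t)=\mu^\eps_t(\R^2)$ is minus the time marginal of $\D^\eps$.
Integrating this identity against $e^{-t/\eps^2}$, we find
$p(0^+)=\eps^{-1}\int_\Sigma e^{-z/\eps}d\HH^2\le L_0$. So
\begin{equation}\label{energy}
\mu^\eps_t(\R^2)+\D^\eps(\R^2\times(0,t))\le L_0\qquad\text{for almost every }t\,.
\end{equation}

For $P\in\Sigma$ with $B_{2\eps}(P)\subset\{z>0\}$ we put
\[
e(P)=\eps^{-2}\int_{\Sigma\cap B_{2\eps}(P)}n_3^2\,d\HH^2=\eps^{-1}\D^\eps(B_{2\eps}(P))\,.
\]

\begin{lemma}\label{flat}
There are universal constants $\delta_0,c,C>0$ with the following property. If
$e(P)\le\delta_0$, then in $B_\eps(P)$ the set $\Sigma$ consists of smooth sheets meeting in
threes at $120$ degrees along smooth curves. In each ball of radius $c\eps$ centered in
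$B_\eps(P)$ it is a small $C^2$ perturbation, at scale $\eps$, of a portion of a vertical
plane or of a vertical cylinder over a standard triod. Moreover, its second fundamental
form $\mathrm{II}$ satisfies
\[
|n_3|+\eps|\mathrm{II}|\le C\sqrt{e(P)}\qquad\text{in }B_\eps(P)\,.
\]
\end{lemma}

\begin{proof}
A vertical translation multiplies the functional by a constant. After rescaling we may
thus assume that $\eps=1$ and $P=0$. Arguing by contradiction, it is enough to show that
every sequence $\Sigma_j$ of minimizers in $B_2$ with $e\to0$ has a subsequence along which
the conclusion holds with fixed $c$ and $C$.

We use~\eqref{area} and the compactness theorem for Caccioppoli
partitions~\cite[Theorem~4.19]{AFP}, which needs no bound on the number of phases. After
relabeling, a subsequence converges to a partition. The usual cut--and--paste argument
shows that the limit is minimizing and that the areas converge locally. Hence $\Sigma_j$
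converges as a varifold, with multiplicity one, to the interface of the limit. This
interface has $n_3=0$, so it is the vertical cylinder over a stationary integral
$1$--varifold, that is, over a locally finite union of segments~\cite{AA}. By minimality no
two segments meet at an angle smaller than $120$ degrees, so they form a regular network.

We now apply the regularity theorems of Allard~\cite{allard} and Simon~\cite{simon} (see
also~\cite[Section~4]{CES}). They state that an integral varifold with bounded mean
curvature which is close, at a small scale, to a multiplicity--one plane, or to the product
of a standard triod and a line, is a small $C^{1,\alpha}$ perturbation of it. By the
regularity theory for such junctions~\cite{KNS,krummel}, the convergence is smooth on
compact subsets of $B_2$. This gives the structure claimed.

Vertical translations preserve criticality, so $n_3$ solves the linearized problem on
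$\Sigma_j$. This is a homogeneous elliptic equation on each sheet. Along the triple curves
the three values of $n_3$, oriented cyclically, add up to zero, and their conormal
derivatives agree up to terms of order zero. The principal part decouples into one
Dirichlet and two Neumann problems, and the coefficients are uniformly smooth. The local
estimates of~\cite{ADN} give $|n_3|+|\nabla n_3|\le C\sqrt e$ in $B_1$. Finally,
$|\mathrm{II}(e_3^\top,\cdot)|=|\nabla n_3|$, where $e_3^\top$ is almost a unit vector, and
$|\operatorname{tr}\mathrm{II}|=|n_3|$. This bounds all of $\mathrm{II}$.
\end{proof}

We call $P$ \emph{good} if $e(P)\le\delta_0$ and \emph{bad} if $e(P)>\delta_0$. Near a good
point $P$ the slices $\Sigma_t$ form a smooth family of networks. Their curvature, their
normal velocity and the velocity of their junctions satisfy
\begin{equation}\label{good}
|k|+|v|+|O'|\le C\sqrt{e(P)}/\eps\,,\qquad|v|=|H|/|n_h|\le2|H|\,.
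\end{equation}
At a junction the normals satisfy $n_h\cdot n_h'=-\frac12-n_3n_3'$ and $|n_h|^2=1-n_3^2$.
Hence \emph{the angles of the slice differ from $120$ degrees by at most $Ce(P)$.}

In any ball of radius $2\eps$, the good part of a slice has length at most $C\eps$ and at
most $C$ junctions. By Fubini's theorem, for every $\psi\ge0$,
\begin{equation}\label{sum}
\int_{\Sigma_t,\text{ good}}\psi\,\frac e{\eps^2}\,ds+\sum_{O\text{ good}}\psi(O)\frac{e(O)}\eps
\le\frac C{\eps^2}\int_{\{|t'-t|\le2\eps^2\}}\psi^*\,d\D^\eps(x,t')\,,
\end{equation}
where $\psi^*(P)$ is the supremum of $\psi$ on $B_{2\eps}(P)$.

Choose a maximal family of bad points $P_i$ at mutual distance at least $4\eps$. The balls
$B_{2\eps}(P_i)$ are disjoint, the balls $B_{4\eps}(P_i)$ cover the bad set, and
\begin{equation}\label{bad}
\D^\eps(B_{2\eps}(P_i))>\delta_0\eps\,.
\end{equation}
By~\eqref{energy} there are at most $CL_0/\eps$ points $P_i$. Each ball lasts a time
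$C\eps^2$. So, outside a set of times of measure $CL_0\eps+2\eps^2$, the whole slice
$\Sigma_t$ consists of good points.

\subsection{Passing to the limit}

\begin{prop}\label{compactdata}
There is a network flow with grains starting from $u_0$, with a universal constant $C_0$.
\end{prop}

\begin{proof}
By~\eqref{F1eps}, \eqref{energy} and Helly's theorem, along a sequence $\eps\to0$ we have
$\D^\eps\to\D$ on $\R^2\times(0,+\infty)$ and $\mu^\eps_t\to\mu_t$ for almost every $t$.
Consequently $A^\eps\to\mu_t\,dt$.

\emph{Condition \rm(F2).} Consider a slice made of good points. In a disc of radius
comparable to $\eps$ around each junction $O$, we bend the three curves by angles at most
$Ce(O)$ so that they meet at exactly $120$ degrees. This changes the curvature by at most
$Ce(O)/\eps$ and gives a regular network $\SS^\eps_t$. For the other times we let
$\SS^\eps_t$ be empty. By~\eqref{good} and~\eqref{sum}, for every ball $B$,
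\begin{equation}\label{kslice}
\int_{\SS^\eps_t\cap B}k^2\,ds\le\frac C{\eps^2}\,
\D^\eps\bigl(B^\eps\times[t-2\eps^2,t+2\eps^2]\bigr)\,,
\end{equation}
where $B^\eps$ is the $C\eps$--neighborhood of $B$. Again by~\eqref{sum}, the bending and
the factor $|n_h|$ change the integral of a fixed test function of $(x,\theta)$ by a
quantity whose integral in time is $O(\eps^2L_0)$.

Along a further subsequence, the weights of $\SS_t^\eps$ thus converge to $\mu_t$ for
almost every $t$. By Lemma~\ref{slices}, we may assume that $\SS^\eps_t\to V_t$ for almost
every $t$, where $V_t$ is integral with weight $\mu_t$. Integrating~\eqref{kslice} in time
and using Fatou's lemma we obtain (F2). The exceptional times carry a vanishing amount of
$A^\eps$. Hence $A^\eps$, lifted by the angle of the slices, converges to $V_t\,dt$.

\emph{Condition {\rm(F1)} and the grains.} The first variation of $\Sigma$ along horizontal
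fields $X(x,\eps z)$ shows that $H_hA^\eps\to\kk\,\mu_t\,dt$. By lower semicontinuity
$|\kk|^2\mu_t\,dt\le\D$, and~\eqref{F1eps} gives (F1) for test functions vanishing near
$t=0$.

Let $\chi^\eps_i$ be the characteristic functions of the phases of
$u^\eps(x,t)=w^\eps(x,t/\eps)$. For $t>0$ we have $|\partial_tu^\eps|\le|H|A^\eps$ and
\[
\sum_i|D_x\chi_i^\eps|\le2A^\eps,\qquad\sum_i|\partial_t\chi^\eps_i|\le2|H|A^\eps.
\]
The trace of $u^\eps$ at $t=0$ differs from $u_0$ on a set of area at most $\eps L_0$. So a
subsequence of $u^\eps$ converges to a function $u$, continuous in time, which
satisfies~\eqref{cont} and $u(0)=u_0$. For almost every $t$ the length measure on the jump
set of $u(t)$ is at most $\mu_t$. By the lower semicontinuity of the perimeter, every limit
of $\mu_t$ as $t\to0$ is at least $\mu_0$. Since $\mu_t(\R^2)\le L_0$, we conclude that
$\mu_t\to\mu_0$. This extends (F1) to the initial time.

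\emph{Condition \rm(F3).} Fix $\varphi\in C^1_c(\R^2\times(0,+\infty))$. Let $\chi$ be a
cutoff that vanishes within distance $\eps$ of the bad set, equals $1$ at distance greater
than $2\eps$ from it, and satisfies $|\nabla\chi|\le1/\eps$ and $|\chi_t|\le1/\eps^2$. We
apply~\eqref{gevol} to the slices, with $g=e^{6i\theta}$ and test function $\varphi\chi$,
and integrate in time. The terms are estimated as follows.
\begin{itemize}
\item By~\eqref{good}, $|kv|\le Ce/\eps^2$. By the estimate on the angles, the term at a
junction $O$ is at most $C|\varphi|\,e\,|O'|\le C|\varphi|\,e/\eps$. By~\eqref{sum}, these
two contributions are at most $C\int|\varphi|^*d\D^\eps$.
\item The terms containing $\nabla\varphi$ are at most $C\int|\nabla\varphi||H|\,dA^\eps$.
\item The terms containing derivatives of $\chi$ have integrand at most
$C|\varphi|/\eps^2$ and are supported in the balls $B_{6\eps}(P_i)$. By~\eqref{area},
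$A^\eps(B_{6\eps}(P_i))\le C\eps^3$. By~\eqref{bad}, their total is at most
$C\sum_i\eps\sup_{B_{6\eps}(P_i)}|\varphi|\le C\int|\varphi|\,d\D^\eps+o(1)$.
\end{itemize}
The set where $\chi\ne1$ meets the support of $\varphi$ in $A^\eps$--measure at most
$CL_0\eps^2$. Hence $\iint\varphi_t\,\chi\,e^{6i\theta}ds\,dt$ converges to
$\iint\varphi_t\,e^{6i\theta}dV_t\,dt$. Moreover $|\varphi|^*\to|\varphi|$ uniformly.
Applying the Cauchy--Schwarz inequality to the second item and letting $\eps\to0$, we
obtain (F3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{exist}]
Given a partition $u_0$, we replace it by a constant outside a large square and apply
Proposition~\ref{compactdata}. Letting the square invade the plane, Lemma~\ref{compact}
gives a flow with grains starting from $u_0$.

Now let $u_0$ be stationary and ergodic, with finite length density. By the pointwise
ergodic theorem we can fix one realization with the following property. The uniform
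distribution of the translates of $(u_0,\mu_0)$ by vectors in $[-N,N]^2$ converges to the
law of $(u_0,\mu_0)$ as $N\to\infty$, and the corresponding means of $\mu_0(B_R)$ stay
bounded for every $R$.

Take any flow with grains starting from this realization, and let $\mathbb P_N$ be the
uniform distribution of its translates by vectors in $[-N,N]^2$. By Lemma~\ref{compact} and
Markov's inequality, the measures $\mathbb P_N$ are tight on the set of flows with grains.
Any limit point is stationary and has the prescribed initial law. Since this law is
ergodic, it is also the initial law of almost every ergodic component.
\end{proof}

\section{Explicit cases and finite networks}

\subsection{Honeycombs and circles}\label{examples}

A regular honeycomb, translated uniformly at random, is an ergodic flow that does not
coarsen. If it is also rotated uniformly at random, it becomes isotropic but is no longer
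ergodic. So both alternatives of Theorem~\ref{main} must be allowed, and neither hypothesis
of its last statement can be dropped.

An isotropic ergodic flow can coarsen arbitrarily slowly. Take $p_j\ge0$ with
$\sum_{j\ge1}p_j\le1/10$, and independent Poisson processes of discs of radius $2^j$ and
intensity $p_j/(\pi4^j)$. Delete each disc that meets another one of equal or larger
radius. Every disc survives with probability at least $e^{-4/10}$, and the survivors are
disjoint. Fill each of them with the concentric circles of integer radius, and let the
circles shrink. By Corollary~\ref{classical} this is a network flow. It is isotropic and
ergodic, and
\[
\ell(t)\ge c\sum_{4^j\ge16t}p_j\,,
\]
which tends to zero as slowly as we wish.

\subsection{Finite networks}\label{finitesec}

Here the ambient space is either a flat torus, or the plane with marked points
$P^1,\dots,P^l$. In the second case a regular network may have end--points, but only at the
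marked points and with at most one curve ending at each of them.

By a \emph{global network flow} we mean a family $V_t$, $t>0$, supported in a fixed compact
set, which satisfies (F1) and (F2) in the following form. In (F1), $\kk$ is the curvature
away from the marked points, while the test functions are unrestricted. In (F2), the ball
is replaced by the whole space, and $\E(V)$ is defined through compact regular networks
lying in a fixed compact set.

This includes the global smooth flows with fixed end--points of~\cite{MNP,MNPS}, also when
they are continued as Brakke flows through a discrete set of singular times. On a torus,
the proof of Proposition~\ref{compactdata} gives such a flow from every partition.

\begin{lemma}\label{loj}
For every $\Lambda>0$ there are a finite set $\mathcal S\subset\R$ and a constant $C$,
depending only on $\Lambda$ and on the ambient space, such that every compact regular
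network $\SS$ of length $L\le\Lambda$ satisfies
\[
\operatorname{dist}(L,\mathcal S)\le C\int_\SS k^2\,ds\,.
\]
\end{lemma}

\begin{proof}
We shall have $0\in\mathcal S$, so we may assume that $\int_\SS|k|\,ds<1/10$; otherwise
$\int_\SS k^2ds\ge1/(100\Lambda)$ and there is nothing to prove. We identify $\R^2$ with
$\mathbb C$. Let $\Gamma$ be a connected component of $\SS$. Since $\theta$ is continuous
modulo $\pi/3$, on each oriented curve $\gamma$ of $\Gamma$ we can write
\[
\tau=\omega_\gamma\,e^{i(\vartheta+\beta)}.
\]
Here $\vartheta$ is a constant, $\beta$ is continuous on $\Gamma$ with
$|\beta|\le\int_\SS|k|\,ds$, and $\omega_\gamma$ is a sixth root of unity. At a junction the
three outgoing $\omega_\gamma$ add up to zero. Hence the chain
$\sum_\gamma\overline{\omega_\gamma}\,[\gamma]$, with coefficients in the lattice
$\Z[e^{i\pi/3}]$, has boundary only at the end--points. Put
\[
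z_\Gamma=\sum_\gamma\overline{\omega_\gamma}\int_\gamma\tau\,ds
=\int_\Gamma e^{i(\vartheta+\beta)}\,ds\,.
\]
In the plane, $z_\Gamma$ is a combination of the points $P^j$ whose coefficients are zero
or sixth roots of unity. On the torus, $z_\Gamma=a\,p_1+b\,p_2$, where $p_1,p_2$ are the
periods and $a,b\in\Z[e^{i\pi/3}]$ satisfy $|a|+|b|\le C\Lambda$. In both cases
$|z_\Gamma|$ belongs to a finite set.

The finite sums of elements of this set that do not exceed $\Lambda$ form a finite set
$\mathcal S$. Since $\int_\Gamma\cos\beta\,ds\le|z_\Gamma|\le\HH^1(\Gamma)$,
\[
0\le L-\sum_\Gamma|z_\Gamma|\le\frac L2\Bigl(\int_\SS|k|\,ds\Bigr)^2
\le\frac{\Lambda^2}2\int_\SS k^2\,ds\,.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{finite}]
The constants in this proof may depend on the flow. By (F1), the total mass $L(t)$ is
nonincreasing and its derivative is minus the time marginal of $\D$. We apply
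Lemma~\ref{loj} with $\Lambda=L(0)+1$ to approximating networks. Together with (F2), it
gives
\[
\operatorname{dist}(L(t),\mathcal S)\le C\,\E(V_t)\le-CL'(t)\qquad\text{for almost every }t\,.
\]
As $L'$ is integrable, the limit $L_\infty$ of $L(t)$ belongs to $\mathcal S$. For large
$t$ the left-hand side equals $L(t)-L_\infty$. Hence the dissipation after time $t$, which
is $L(t)-L_\infty$, is at most $Ce^{-2ct}$. By the Cauchy--Schwarz inequality on time
intervals of length one,
\[
\int_t^{+\infty}\!\!\int|\kk|\,d\mu_s\,ds\le Ce^{-ct}.
\]
By (F1) there is then a measure $\mu_\infty$ such that
\[
\Bigl|\int\zeta\,d\mu_t-\int\zeta\,d\mu_\infty\Bigr|\le C\|\zeta\|_{C^1}\,e^{-ct}
\]
for every $\zeta\in C^1$ and almost every $t$. Finally, $\int|\kk|^2d\mu_t\to0$ along a
sequence of times. By Allard's compactness theorem and~\cite{AA}, away from the marked
points $\mu_\infty$ is a locally finite union of segments with integer multiplicities,
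critical for the length.
\end{proof}

\end{document}
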